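\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\hT}{\widehat T}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Hartshorne's conjecture for varieties with a torus action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
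We prove Hartshorne's conjecture on complete intersections, in its full range of dimensions, for varieties with a nontrivial action of $\C^*$. More precisely, a nonsingular complex subvariety of $\PP^N$ of dimension greater than $2N/3$ which admits such an action is a linear space or a quadric. Nothing is assumed about the fixed points, the degree or the defining equations. The bound on the dimension is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a nonsingular irreducible complex projective variety of dimension $n$ and codimension $c$. In 1974 Hartshorne \cite{Ha} conjectured that $X$ is a complete intersection as soon as $3n>2N$, that is, $n\geq 2c+1$. The inequality cannot be weakened, because of the Grassmannian $\mathrm{Gr}(2,5)\subset\PP^9$ and the ten dimensional spinor variety $S_{10}\subset\PP^{15}$. Barth \cite{Ba} and Larsen \cite{La} showed that $X$ has the cohomology of a complete intersection in degrees up to $n-c$, and Zak \cite{Zak} showed that $X$ is linearly normal in the range of the conjecture.

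The conjecture itself is known only under additional hypotheses. In codimension two it holds for small degree by the work of Ran \cite{Ran}, and for Fano manifolds by the work of Ballico and Chiantini \cite{BC}. In arbitrary codimension, Faltings \cite{Fa} treated varieties defined by few equations, and Bertram, Ein and Lazarsfeld \cite{BEL} treated varieties defined by equations of degree at most $N/2c$. Varieties of degree less than their dimension are the subject of the recent preprint \cite{deg}. The result closest to ours is due to Ionescu and Russo \cite{IR}. By studying the lines through a general point, they proved the conjecture in the whole range $n\geq 2c+1$ for varieties cut out scheme theoretically by quadrics. They also singled out the case of Fano manifolds as an open problem (see \cite[Conjecture 3.2]{IR} and \cite[Section 6]{IR2}).

Another natural hypothesis is symmetry, since both $\mathrm{Gr}(2,5)$ and $S_{10}$ are homogeneous. For the companion problem on vector bundles, Kaneyama \cite{Ka} and Klyachko \cite{Kl} proved that a bundle of rank less than $N$ on $\PP^N$ splits if it is equivariant for a maximal torus. Ilten and S\"u\ss{} \cite{IS} obtained splitting theorems for certain subtori. The aim of this paper is to prove the conjecture on complete intersections when the torus has dimension one.

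\begin{mainthm}
Let $X\subset\PP^N$ be a nonsingular irreducible complex projective variety of dimension $n>2N/3$. If $X$ admits a nontrivial algebraic action of $\C^*$, then $X$ is a linear subspace or a quadric hypersurface in a linear subspace.
\end{mainthm}

Let $E$ be the normal bundle of $X$ twisted by $\OO(-1)$, and write $\det E=\OO_X(k)$. A comparison of weights shows that $k\leq c$, so $X$ is a Fano manifold covered by lines. The same inequality holds for the varieties considered in \cite{IR}. For those varieties, however, every summand of $E$ on every line has degree at most one. This information is not available to us, and the main difficulty is to control the lines on which a larger summand occurs.

In Section 3 we study these lines when $k<c$, without using a group action. We call a line \emph{regular} if it is free and all summands of $E$ on it have degree at most one. We prove that $2k\geq c+2$ (Proposition \ref{count}), and that a complete family of regular lines through a point has dimension at most $c-k$ (Theorem \ref{nofamily}). The proof uses Barth's theorem both for $X$ and for the variety of lines through a general point. In one borderline case neither is sufficient, and there we use Ein's work on dual varieties \cite{Ein}.

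In Section 4 we study $X$ near the fixed components of lowest and highest weight. We first exclude $k=c\geq2$ (Proposition \ref{kequalsc}). Then we show that either an invariant conic forces $2k\leq c+1$ (Proposition \ref{conic}), or $X$ contains a large linear space swept out by regular lines through a fixed point (Proposition \ref{linear}). In Section 5 we check that each alternative contradicts Section 3.

For a nondegenerate $X$ with $n\geq 2c+1$ and $c\geq 2$, our results are the following.
\begin{enumerate}
\item $X$ admits no nontrivial action of an algebraic torus (Theorem \ref{main}).
\item The identity component of $\Aut(X)$ is unipotent, and every compact subgroup of $\Aut(X)$ is finite (Corollary \ref{aut}).
\end{enumerate}
Actions of the additive group are not treated here.

\section{Preliminaries}

In this section we fix the notation and state the known results which we use. We work over $\C$, and varieties are irreducible. For a vector space $V$, we denote by $\PP(V)$ the space of one dimensional subspaces. The affine cone over $Z\subset\PP(V)$ is written $\widehat Z$.

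\subsection{Subvarieties of small codimension}

Let $X\subset\PP(V)=\PP^N$ be nonsingular, of dimension $n$ and codimension $c$, with hyperplane class $H$. Let $\hT\subset V\otimes\OO_X$ be the bundle of tangent spaces to $\hX$, and put
\[
E=(V\otimes\OO_X)/\hT=\mathcal N_{X/\PP^N}(-1).
\]
The bundle $E$ is globally generated of rank $c$. The fibre $E_x^\vee\subset V^\vee$ consists of the equations of the hyperplanes tangent to $X$ at $x$. There is an exact sequence
\begin{equation}\label{euler}
0\to\OO_X(-1)\to\hT\to T_X(-1)\to0.
\end{equation}
Hence $\det E=\OO_X(k)$ if and only if $-K_X=(n+1-k)H$.

\begin{thm}[Barth \cite{Ba}, Larsen \cite{La}]\label{barth}
The restriction $H^q(\PP^N,\Z)\to H^q(X,\Z)$ is an isomorphism for $q\leq n-c$. If $n-c\geq2$, then $\Pic X=\Z H$.
\end{thm}

\begin{thm}[Zak \cite{Zak}, see also {\cite[Section 3.4]{Laz}}]\label{zak}
Assume that $X$ is nondegenerate and $c\geq1$.
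\begin{enumerate}[\rm(i)]
\item The locus along which a hyperplane is tangent to $X$ has dimension at most $c-1$.
\item The Gauss map $x\mapsto\hT_x$ is finite.
\item If $3n>2(N-1)$, then $V^\vee=H^0(X,\OO_X(1))$.
\end{enumerate}
\end{thm}

The locus along which a general tangent hyperplane is tangent to $X$ is a linear space, by biduality. It is called a general contact locus.

\begin{thm}[Ein {\cite[Section 2]{Ein}}]\label{ein}
If $X$ is not linear and a general contact locus $\Pi$ has positive dimension, then $\mathcal N_{\Pi/X}\cong\mathcal N_{\Pi/X}^\vee(1)$.
\end{thm}

We also need the case of genus six in the classification of Fano manifolds of index $n-2$.

\begin{thm}[Mukai \cite{Mu}]\label{mukai}
If $\Pic X=\Z H$, $-K_X=(n-2)H$ and $h^0(X,\OO_X(1))=n+5$, then $n\leq6$.
\end{thm}

\subsection{Lines and vanishing theorems}

A line $\ell\subset X$ is \emph{free} if all summands of $T_X|_\ell$ have nonnegative degree. For $x\in X$, let $L_x\subset\PP(T_xX)=\PP^{n-1}$ be the scheme of lines in $X$ through $x$.

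\begin{prop}[see {\cite[Sections II.3 and V.1]{Ko}}, {\cite[Section 1]{Hw}}]\label{lines}
The space of pairs $(x,\ell)$, where $\ell$ is a free line through $x$, is smooth over $X$. If $-K_X=iH$ with $2i>n+1$ and $x$ is general, then all lines through $x$ are free, and $L_x$ is nonempty and nonsingular of pure dimension $i-2$.
\end{prop}

The tangent space of $L_x$ at $\ell$ is $H^0(\mathcal N_{\ell/X}(-x))$. In other words, the tangent space to the cone $\widehat L_x\subset\hT_x/\widehat x$ along $\ell$ is
\begin{equation}\label{tangentL}
H^0(\ell,\hT|_\ell)/\widehat x .
\end{equation}

\begin{thm}[see {\cite[Section 7.3]{Laz}}]\label{vanishing}
Let $Z$ be a nonsingular projective variety, $G$ a globally generated bundle on $Z$ and $A$ an ample line bundle.
\begin{enumerate}[\rm(i)]
\item {\rm(Griffiths)} $H^q(Z,K_Z\otimes G\otimes\det G\otimes A)=0$ for $q>0$.
\item {\rm(Le Potier)} $H^q(Z,G^\vee\otimes A^{-1})=0$ for $q\leq\dim Z-\rk G$.
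\end{enumerate}
\end{thm}

\subsection{Equivariant bundles on invariant curves}\label{sec:curves}

Let $\C^*$ act linearly on $V$. The weight of a fixed point $p\in\PP(V)$ means the weight of the line $\widehat p$. Let $C\subset\PP(V)$ be a nonsingular curve which is the closure of an orbit. Denote its fixed points by $p,r$ and their weights by $w_p<w_r$. Every equivariant vector bundle on $C$ is a direct sum of equivariant line bundles (see \cite{Kl}, \cite{Ku}). If an equivariant line bundle $M$ has weight $m$ at $p$ and weight $m'$ at $r$, then
\begin{equation}\label{degree}
\deg M=\frac{m-m'}{w_r-w_p}\,\deg C .
\end{equation}
Indeed $\deg M$ is proportional to $m-m'$, and $\OO_C(1)$ has weights $-w_p$ and $-w_r$.

\section{Lines on Fano manifolds of small codimension}

No group action is assumed in this section. Throughout it, $X$ is nondegenerate and
\begin{equation}\label{standing}
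n\geq 2c+1,\qquad \det E=\OO_X(k),\qquad z:=c-k\geq1 .
\end{equation}
Fix a general point $x\in X$ and put $L=L_x$. By Proposition \ref{lines}, $L$ is nonsingular of pure codimension $k$ in $\PP^{n-1}$, and
\[
\dim L=n-1-k\geq c .
\]
Since $2k\leq n-1$, any two components of $L$ would meet. Hence $L$ is irreducible. Let $h$ be its hyperplane class. We have $\dim L-k\geq 2z$, so Theorem \ref{barth} applied to $L$ gives
\begin{equation}\label{barthL}
H^{2j}(L,\Q)=\Q h^j\qquad\text{for } j\leq z .
\end{equation}

\subsection{Hyperplanes tangent along a line}

For any line $\ell\subset X$ we have $E|_\ell=\bigoplus_{j=1}^c\OO(a_j)$, where $a_j\geq0$ and $\sum a_j=k$.

\begin{defn}
A line $\ell\subset X$ is \emph{regular} if it is free and $a_j\leq1$ for all $j$.
\end{defn}

This is an open condition on $\ell$. Let $B\subset L$ be the closed set of lines which are not regular.

Let $\rho:\mathcal P\to L$ be the universal line, $e:\mathcal P\to X$ the evaluation map and $D\subset\mathcal P$ the section contracted to $x$. For every $\ell\in L$ we have $h^0(E^\vee|_\ell(-x))=0$ and $h^1(E^\vee|_\ell(-x))=k$. So
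\[
R:=R^1\rho_*\big(e^*E^\vee(-D)\big)
\]
is a vector bundle of rank $k$, and its formation commutes with base change. Restriction to $D$ gives a connecting homomorphism
\[
\varphi:E_x^\vee\otimes\OO_L\longrightarrow R .
\]
At a point $\ell$, the kernel of $\varphi$ is $H^0(E^\vee|_\ell)$ and its cokernel is $H^1(E^\vee|_\ell)$. Thus the kernel consists of the equations of the hyperplanes tangent to $X$ along all of $\ell$. Since every line in $L$ is free, $B$ is exactly the locus where $\varphi$ is not surjective.

\begin{prop}\label{count}
We have $n-2k\leq c-1$. In particular
\[
2k\geq c+2\qquad\text{and}\qquad n-c\geq 2z+3 .
\]
If $n-c=2z+3$, then $n=2c+1$, $c=2k-2$, and a general contact locus of $X$ has dimension $c-1$.
\end{prop}

\begin{proof}
Consider the closed set of pairs $(\ell,[\lambda])\in L\times\PP(E_x^\vee)$ with $\varphi_\ell(\lambda)=0$. Its fibres over $L$ have dimension at least $z-1$. So it has a component $I$ of dimension at least $n-k+z-2$. The nonempty fibres of $I\to\PP(E_x^\vee)=\PP^{c-1}$ then have dimension at least $n-2k-1$. They have dimension at least $n-2k$ if this map is not surjective. The hyperplane $\lambda=0$ is tangent to $X$ along the cone over the fibre at $[\lambda]$. By Theorem \ref{zak}(i) we get $n-2k\leq c-1$, and in case of equality the map is surjective.

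It follows that $2k\geq n-c+1\geq c+2$, and that
\[
n-c-2z=n-3c+2k\geq 2n-4c+1\geq3 .
\]
If both inequalities in this display are equalities, then $n=2c+1$ and $n-2k=c-1$. Hence $c=2k-2$. Moreover every hyperplane tangent at the general point $x$ is tangent along a set of dimension $c-1$.
\end{proof}

The next lemma uses the Chern class argument of Tango \cite{Ta}. It plays the role which Faltings' criterion \cite{Fa} plays in \cite{IR}.

\begin{lemma}\label{nonempty}
The set $B$ is nonempty.
\end{lemma}

\begin{proof}
Suppose that $B$ is empty. Then $K=\ker\varphi$ is a subbundle of rank $z$, and $c(K)c(R)=1$. By \eqref{barthL}, $c(K)=f(h)$ for a polynomial $f$ of degree at most $z$. Hence $c(R)=g(h)$ for a polynomial $g$ of degree at most $k$. Since $z+k=c\leq\dim L$, the relation $f(h)g(h)=1$ is an identity of polynomials. So $f=1$, and $c_1(K)=0$ in rational cohomology. The morphism from $L$ to the Grassmannian of $E_x^\vee$ defined by $K$ is therefore constant. Thus one hyperplane is tangent to $X$ along the whole cone over $L$. This cone has dimension $n-k>c-1$, which contradicts Theorem \ref{zak}(i).
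\end{proof}

\subsection{The borderline case}

The method of the following proof, namely vanishing theorems for the normal bundle of a contact locus, goes back to Ein \cite[Section 4]{Ein}.

\begin{lemma}\label{borderline}
If $n-c=2z+3$, then $L$ is a linear space.
\end{lemma}

\begin{proof}
By Proposition \ref{count} we have $k=z+2$ and $c=2z+2$. There is a general contact locus $\Pi\cong\PP^d$ through $x$, where $d=c-1=2z+1$.

If $z=1$, then $n=9$, $N=13$ and $-K_X=7H$. By Theorems \ref{barth} and \ref{zak}(iii), $\Pic X=\Z H$ and $h^0(\OO_X(1))=14$. This contradicts Theorem \ref{mukai}. So $z\geq2$.

Put
\[
F=\mathcal N_{\Pi/X}(-1)=\hT|_\Pi/(\widehat\Pi\otimes\OO_\Pi)\subset (V/\widehat\Pi)\otimes\OO_\Pi .
\]
Its rank is $n-d=2k$, and $F^\vee\cong F(1)$ by Theorem \ref{ein}. Hence $F(1)$ is globally generated with determinant $\OO(k)$, and
\[
F|_\ell\cong\OO^{\oplus k}\oplus\OO(-1)^{\oplus k}\qquad\text{for every line }\ell\subset\Pi .
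\]
Sections of $F$ are constant vectors, so $H^0(F)\to H^0(F|_\ell)$ is injective. Thus $s:=h^0(F)$ satisfies $0\leq s\leq k$. We claim that $s=k$.

By Theorem \ref{vanishing}(i), $F(a)$ has no higher cohomology for $a\geq k-d+1=2-z$. It has no sections for $a<0$. Writing $\chi_j=\chi(F(-j))$, we get $\chi_0=s$ and $\chi_j=0$ for $1\leq j\leq z-2$. Since $d$ is odd, Serre duality gives $\chi_{d-j}=-\chi_j$. The $d$-th difference of the Hilbert polynomial of $F$ is its rank. Therefore
\[
k=\frac12\sum_{j=0}^d(-1)^j\binom dj\chi_j
=s+(-1)^{z-1}\binom d{z-1}\chi_{z-1}+(-1)^z\binom dz\chi_z .
\]
So $k-s$ is divisible by $\Delta=\gcd\big(\binom d{z-1},\binom dz\big)$. For $z=2$ we have $\Delta=5>4=k$. For $z\geq3$, the identity $(z+2)\binom d{z-1}=z\binom dz$ gives
\[
(z+2)\Delta=\gcd(z,z+2)\binom{2z+1}z>(z+2)^2 .
\]
In both cases $\Delta>k$, and the claim follows.

Hence $H^0(F|_\ell)=H^0(F)$ for every line $\ell\subset\Pi$. So the subspace $H^0(\hT|_\ell)\subset V$ does not depend on $\ell\subset\Pi$. By \eqref{tangentL}, the Gauss map of $L$ is constant on the $\PP^{d-1}$ of lines in $\Pi$ through $x$. Theorem \ref{zak}(ii), applied in the linear span of $L$, shows that $L$ is linear.
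\end{proof}

\subsection{Complete families of regular lines}

\begin{lemma}\label{chernR}
We have $c_j(R)\in\Q h^j$ for all $j\leq z+1$.
\end{lemma}

\begin{proof}
This is clear if $L$ is linear. By Proposition \ref{count} and Lemma \ref{borderline}, we may therefore assume that $n-c\geq2z+4$. Then $\ch_l(E)\in\Q H^l$ for $l\leq z+2$, by Theorem \ref{barth}.

By the Grothendieck--Riemann--Roch theorem, $\ch_j(R)$ is the image under $\rho_*$ of a polynomial in $[D]$, $c_1(T_\rho)$ and the classes $e^*\ch_l(E)$ with $l\leq j+1$. Now $\rho$ is the restriction to $L$ of the $\PP^1$-bundle $\mathrm{Bl}_x\PP(V)\to\PP(V/\widehat x)$. For $j\leq z+1$, all the above classes are restricted from $\mathrm{Bl}_x\PP(V)$. Hence $\ch_j(R)$ is restricted from $\PP(V/\widehat x)$, and so it is a multiple of $h^j$.
\end{proof}

\begin{prop}\label{complement}
The class $h^{z+1}$ vanishes in $H^{2z+2}(L\setminus B,\Q)$.
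\end{prop}

\begin{proof}
By Lemma \ref{nonempty}, $B$ is nonempty. It is the locus where a map from a bundle of rank $c$ to a bundle of rank $k$ is not surjective. So each of its components has codimension at most $c-k+1=z+1$.

Suppose that some component has codimension $b\leq z$. By \eqref{barthL} its class is a positive multiple of $h^b$, so $h^b$ already vanishes on $L\setminus B$. Otherwise $B$ has pure codimension $z+1$. By Porteous' formula \cite[Theorem 14.4]{Fu}, the class of a nonzero effective cycle supported on $B$ is then a polynomial in the Chern classes of $R$. By Lemma \ref{chernR} this class is a positive multiple of $h^{z+1}$.
\end{proof}

It is important in the next statement that the point $y$ need not be general.

\begin{thm}\label{nofamily}
Let $X$ be nondegenerate and satisfy \eqref{standing}, and let $y\in X$ be any point. If $S\subset L_y$ is a closed subvariety consisting of regular lines, then $\dim S\leq c-k$.
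\end{thm}

\begin{proof}
Let $\mathcal U\subset\PP(T_X)$ be the space of pairs consisting of a point of $X$ and a regular line through it. The class $\eta=c_1(\OO_{\PP(T_X)}(1))$ restricts to the hyperplane class on each fibre of $\pi:\mathcal U\to X$. By Proposition \ref{lines}, $\pi$ is a submersion of manifolds. Choose a horizontal distribution for $\pi$. Since $S$ is compact, parallel transport along sufficiently short paths from $y$ is defined on all of $S$.

General points are dense in $X$ for the classical topology. Hence the inclusion $S\to\mathcal U$ is homotopic to a continuous map into $\pi^{-1}(x)=L\setminus B$, for some general point $x$ near $y$. By Proposition \ref{complement}, $\eta^{z+1}$ vanishes on $S$. As $\eta$ is ample on $S$, we conclude that $\dim S\leq z$.
\end{proof}

\section{The normal bundle along the extremal fixed components}

In this section $\C^*$ acts linearly on $V$ and nontrivially on $\PP(V)$. We assume that $X\subset\PP(V)$ is nonsingular, nondegenerate and invariant, that $c\geq1$, and that $\det E=\OO_X(k)$. No inequality between $n$ and $c$ is needed.

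\subsection{Weights and local equations}

After composing the action with $t\mapsto t^2$ and twisting by a character, we may assume that the smallest and largest weights of $V$ are opposite to each other. We divide all weights by the largest one. Thus
\[
V=\bigoplus_{w\in[-1,1]\cap\Q}V_w,\qquad V_{-1}\neq0,\quad V_1\neq0 .
\]
Put $Y_-=X\cap\PP(V_{-1})$ and $Y_+=X\cap\PP(V_1)$. They are unions of components of the fixed locus, so they are nonsingular. Since $X$ is nondegenerate, the projection to $\PP(V_{-1})$ is defined on a dense open subset of $X$. There it agrees with the map $x\mapsto\lim_{t\to0}t\cdot x$, so its image is $Y_-$. Hence $Y_-$ is nonempty and irreducible, and the same holds for $Y_+$. Inverting the action exchanges $Y_-$ and $Y_+$.

Over $Y_\pm$, the bundles $\hT$ and $E$ decompose into weight subbundles $\hT_w$ and $E_w=(V_w\otimes\OO)/\hT_w$. We write
\[
e_w=\rk E_w|_{Y_-},\qquad e'_w=\rk E_w|_{Y_+},\qquad
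\tau=\rk\hT_1|_{Y_-},\qquad\tau'=\rk\hT_{-1}|_{Y_+}.
\]
Note that $\rk\hT_{-1}|_{Y_-}=\dim Y_-+1$.

\begin{lemma}\label{klec}
We have $2k=\sum_w w(e_w-e'_w)$. In particular $k\leq c$, and $k=c$ only if $e_1=e'_{-1}=c$.
\end{lemma}

\begin{proof}
The linearizations of $\det E$ and $\OO_X(k)$ differ by a character. So the difference between the weights along $Y_-$ and along $Y_+$ is the same for both. The remaining assertions follow from $|w|\leq1$.
\end{proof}

In the next lemma $y$ is a vector, and $\hT_y$, $E_y$ denote the fibres at the point $[y]$.

\begin{lemma}\label{local}
Let $0\neq y\in\widehat Y_-$. There is a quadratic map $q_y:\hT_{y,0}\to E_{y,1}$ with the following property. For $v=\sum_{w\geq0}v_w$ with $v_w\in V_w$, we have $y+v\in\hX$ if and only if
\[
v_w\in\hT_{y,w}\ \text{ for }0\leq w<1,\qquad\text{and}\qquad v_1\equiv q_y(v_0)\pmod{\hT_{y,1}}.
\]
The map $q_y$ depends algebraically on $y$, and $q_{sy}=s^{-1}q_y$ for $s\in\C^*$.
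\end{lemma}

\begin{proof}
Choose a graded decomposition $V=\C y\oplus U\oplus W$ with $\hT_y=\C y\oplus U$. In the affine chart $y+(U\oplus W)$, a vector of $V_w$ has weight $w+1\in[0,2]$. Near $y$, the variety $X$ is the graph of a holomorphic map $f$ from a neighbourhood of $0\in U$ to $W$. The Taylor series of $f$ is equivariant and has no terms of degree less than two.

Restrict $f$ to $U_{\geq0}$. All variables then have weight at least $1$ in the chart, while the values have weight at most $2$. So the restriction is a quadratic map in the variables of $U_0$, with values in $W_1\cong E_{y,1}$. Call it $q_y$. This proves the criterion for small $v$. It holds for all $v$, because both conditions are invariant under the action on the chart, and this action contracts $y+v$ to $y$. Finally, $2q_y$ is the restriction to $\hT_{y,0}$ of the second fundamental form of the cone $\hX$ at $y$. This gives the last assertion.
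\end{proof}

By symmetry, for $0\neq y'\in\widehat Y_+$ there is a quadratic map $q'_{y'}:\hT_{y',0}\to E_{y',-1}$ with the corresponding property. We write $q\equiv0$ if all the maps $q_y$ vanish, and similarly for $q'$.

\begin{lemma}\label{bothends}
We have $q\equiv0$ if and only if $q'\equiv0$.
\end{lemma}

\begin{proof}
Suppose that $q\equiv0$ and $q'_{y'}(u)\neq0$. Choose $y\in V_{-1}$ representing $q'_{y'}(u)$. Then $y\notin\hT_{y',-1}$ and $y+u+y'\in\hX$. In particular $0\neq y\in\widehat Y_-$. Lemma \ref{local} at $y$ shows first that $y'\in\hT_{y,1}$, and then that $y+y'\in\hX$. The same lemma at $y'$ now gives $y\in\hT_{y',-1}$, a contradiction. The converse is symmetric.
\end{proof}

\subsection{The case $k=c$}

Here we meet a variety with two projective bundle structures over projective spaces. Such varieties were classified by Sato \cite{Sa}. We give a direct argument for what we need.

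\begin{prop}\label{kequalsc}
If $k=c$, then $c=1$.
\end{prop}

\begin{proof}
Suppose that $k=c\geq2$. By Lemma \ref{klec}, $E|_{Y_-}$ has pure weight $1$ and $E|_{Y_+}$ has pure weight $-1$. Hence
\[
Y_-=\PP(V_{-1}),\qquad Y_+=\PP(V_1),\qquad\dim V_{-1}=c+\tau',\qquad\dim V_1=c+\tau .
\]
Both spaces have positive dimension, and $\det E$ is nontrivial on them. So $\tau,\tau'\geq1$.

Let $J\subset Y_-\times Y_+$ be the set of pairs which span a line contained in $X$, with projections $\pi_-$ and $\pi_+$. By Lemma \ref{local},
\[
J=\PP(\hT_1|_{Y_-})=\PP(\hT_{-1}|_{Y_+}).
\]
Comparing Euler characteristics gives $(c+\tau')\tau=(c+\tau)\tau'$. So $\tau=\tau'$, and both $Y_-$ and $Y_+$ have dimension $a=c+\tau-1$. If $\tau=1$, then $J$ is the graph of an isomorphism $Y_-\cong Y_+$. Then $\hT_1|_{Y_-}=\OO(-1)$ and $k=1$, a contradiction. So $\tau\geq2$.

The two descriptions of $J$ give two descriptions of its normal bundle in $Y_-\times Y_+$, namely
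\[
\pi_-^*E\otimes\pi_+^*\OO(1)\cong\pi_+^*E\otimes\pi_-^*\OO(1).
\]
Thus $\pi_-^*E(-1)\cong\pi_+^*E(-1)$. Let $h_\pm$ be the pullbacks to $J$ of the hyperplane classes, and write $c_j(E(-1)|_{Y_-})=\gamma_jH^j$. For $1\leq j\leq c$, the class $\gamma_jh_-^j$ is a multiple of $h_+^j$. Hence
\[
\gamma_j\,h_-^j\,h_+^{a+1-j}=0 .
\]
Put $\delta=\dim J=a+\tau-1$. The number $h_-^\alpha h_+^{\delta-\alpha}$ is positive for $\alpha=\tau-1$ and for $\alpha=a$. By the Khovanskii--Teissier inequalities \cite[Section 1.6]{Laz}, it is positive for all $\alpha$ in between. Take $\alpha=\max(j,\tau-1)$. Then $\alpha\geq j$ and $\delta-\alpha\geq a+1-j$, so $h_-^jh_+^{a+1-j}\neq0$. Therefore $\gamma_j=0$.

It follows that $c(E|_{Y_-})=(1+H)^c$, so $c(\hT_1|_{Y_-})=(1+H)^{-c}$. This class has a nonzero term in degree $a$. That is impossible, since $\hT_1|_{Y_-}$ has rank $\tau<a$.
\end{proof}

\subsection{Invariant conics}

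\begin{prop}\label{conic}
If $q\not\equiv0$, then $2k\leq c+1$.
\end{prop}

\begin{proof}
By Lemma \ref{bothends} the hypothesis is symmetric, so we may assume that $\tau\leq\tau'$. We first show that
\begin{equation}\label{sourcebound}
\dim Y_--e_0\leq\tau .
\end{equation}
The total space of $\hT_0|_{Y_-}$ is a nonsingular subvariety of $Y_-\times V_0$ of codimension $e_0$. Let $([y],u)$ be a general point of it, so that $q_y(u)\neq0$. Let $Z\subset Y_-$ be the component through $[y]$ of its fibre over $u\in V_0$. Then $Z$ is projective, it is nonsingular by generic smoothness, and $\dim Z\geq\dim Y_--e_0$.

By the last assertion of Lemma \ref{local}, evaluation of $q$ at $u$ defines a nonzero section of $E_1(-1)|_Z$. Consider the sequence
\[
0\to\hT_1(-1)|_Z\to V_1\otimes\OO_Z(-1)\to E_1(-1)|_Z\to0 .
\]
The dual of $\hT_1|_Z$ is globally generated of rank $\tau$. If $\dim Z>\tau$, then $H^1(Z,\hT_1(-1))=0$ by Theorem \ref{vanishing}(ii), and also $H^0(Z,\OO_Z(-1))=0$. The section would then vanish. So $\dim Z\leq\tau$, which proves \eqref{sourcebound}.

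Now choose $y'\in V_1$ representing $q_y(u)$. The vectors $y,u,y'$ are nonzero, and $y+u+y'\in\hX$. The closure of the orbit of this point is a nonsingular conic $C\subset X$ joining $Y_-$ to $Y_+$. Split $E|_C$ into equivariant line bundles, with weights $m_j$ at $[y]$ and $m'_j$ at $[y']$. By \eqref{degree}, their degrees are the numbers $m_j-m'_j$.

If $m_j\notin\Z$, then $m'_j\notin\Z$. Both weights then lie strictly between $-1$ and $1$, so the degree is at most one. There are $c-e_{-1}-e_0-e_1$ such summands. The other summands have total degree $(e_1-e_{-1})-(e'_1-e'_{-1})$. Hence
\[
2k=\deg E|_C\leq c-e_0-2e_{-1}-e'_1+e'_{-1}\leq c-e_0+(e'_{-1}-e_{-1}).
\]
Computing $\dim V_{-1}$ along $Y_-$ and along $Y_+$ gives $e'_{-1}-e_{-1}=\dim Y_-+1-\tau'$. Together with \eqref{sourcebound}, this yields $2k\leq c+1+\tau-\tau'\leq c+1$.
\end{proof}

\subsection{Invariant linear spaces}

\begin{prop}\label{linear}
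Suppose that $q\equiv0$. Then there are a point $p\in X$ and a linear space $S\subset L_p$ consisting of regular lines such that $2\dim S\geq n-c-1$.
\end{prop}

\begin{proof}
Let $p\in Y_-$ and $p'\in Y_+$. We have
\[
\dim\hT_{p,\geq0}+\dim\hT_{p',\leq0}\geq(\dim V_{\geq0}-c)+(\dim V_{\leq0}-c)\geq n-c+1 .
\]
By Lemma \ref{bothends} we may invert the action, so we may assume that $2\dim\hT_{p,\geq0}\geq n-c+1$. By Lemma \ref{local}, the linear space
\[
\Lambda_p=\PP(\widehat p\oplus\hT_{p,\geq0})
\]
is contained in $X$, and the same holds at every point of $Y_-$. Let $S\cong\PP(\hT_{p,\geq0})$ be the space of lines in $\Lambda_p$ through $p$. It has the required dimension.

The lines in $S$ which are not regular form a closed invariant subset. If this subset is nonempty, it contains an invariant line. So it suffices to consider a line $\ell$ joining $p$ to a fixed point $r\in\Lambda_p$ of weight $w\geq0$. Split $T_X|_\ell$ and $E|_\ell$ equivariantly.

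\smallskip
\noindent\emph{The line $\ell$ is free.} The weights of $T_X$ are at least $0$ at $p$, and at most $1-w$ at $r$. By \eqref{degree}, every summand of $T_X|_\ell$ has degree at least $(w-1)/(w+1)$. So a negative summand can occur only if $w=0$, and then its fibre at $p$ has weight $0$. Such a fibre is spanned by a vector $\xi\in T_pY_-$.

Move $p$ along an arc $p(s)\in Y_-$ in the direction $\xi$. Since $\hT_0$ is a vector bundle on $Y_-$, we can move $r$ along an arc $r(s)\in\PP(\hT_{p(s),0})$. The lines joining $p(s)$ to $r(s)$ lie in $\Lambda_{p(s)}\subset X$. Hence $\xi$ is the value at $p$ of a section of $T_X|_\ell$. This is impossible for a nonzero vector in a negative summand.

\smallskip
\noindent\emph{The summands of $E|_\ell$ have degree at most one.} The weights of $E$ at $p$ and $r$ lie in $[-1,1]$. By \eqref{degree}, every summand has degree at most $2/(w+1)$. So we only have to exclude the case where $w=0$ and there is a summand $\OO(2)$ with weight $1$ at $p$ and weight $-1$ at $r$.

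Such a summand has a nonzero section $\sigma$ vanishing at $p$ and $r$, and $\sigma$ has weight $0$. Since $\ell$ is free, \eqref{euler} gives $H^1(\hT|_\ell)=0$. So $V\to H^0(E|_\ell)$ is surjective, and $\sigma$ is the image of a vector $u\in V_0$. As $\sigma$ vanishes at $p$, we have $u\in\hT_{p,0}\subset\widehat\Lambda_p$. But $\ell\subset\Lambda_p\subset X$, so $\widehat\Lambda_p$ is contained in $\hT$ at every point of $\ell$. Hence $\sigma=0$, a contradiction.
\end{proof}

\section{Varieties of small codimension with a torus action}

\subsection{Proof of the main theorem}

\begin{thm}\label{main}
Let $X\subset\PP^N$ be a nonsingular projective variety of dimension $n>2N/3$ with a nontrivial algebraic action of $\C^*$. Then $X$ is a linear subspace or a quadric hypersurface in a linear subspace. In particular $X$ is a complete intersection.
\end{thm}

\begin{proof}
Replace $\PP^N$ by the linear span $\PP(V)$ of $X$. The inequality $n\geq2c+1$ is preserved, and we may assume that $c\geq1$. By Theorem \ref{barth}, $\det E=\OO_X(k)$ for some integer $k$. The bundle $\OO_X(1)$ admits a linearization, and $V^\vee=H^0(\OO_X(1))$ by Theorem \ref{zak}(iii). So the action is induced by a linear action on $V$, and Section 4 applies.

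By Lemma \ref{klec}, $k\leq c$. If $c=1$, then $X$ is a nondegenerate hypersurface of degree $k+1\leq2$, so it is a quadric.

Suppose that $c\geq2$. By Proposition \ref{kequalsc}, $z=c-k\geq1$, so Section 3 applies as well. Proposition \ref{count} gives
\[
2k\geq c+2\qquad\text{and}\qquad n-c\geq2z+3 .
\]
By the first inequality and Proposition \ref{conic}, we have $q\equiv0$. Proposition \ref{linear} then gives a linear space $S$ of regular lines through a point, with
\[
2\dim S\geq n-c-1\geq2z+2 .
\]
This contradicts Theorem \ref{nofamily}.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{aut}
Let $X\subset\PP^N$ be a nonsingular projective variety of dimension $n>2N/3$ which is neither a linear space nor a quadric. Then the identity component of $\Aut(X)$ is unipotent. Every reductive subgroup and every compact subgroup of $\Aut(X)$ is finite.
\end{cor}

\begin{proof}
By Theorem \ref{barth}, $\Pic X=\Z H$. So $\Aut(X)$ preserves $H$ and is a linear algebraic group. By Theorem \ref{main} it contains no nontrivial torus, so its identity component is unipotent. A complex unipotent group has no nontrivial reductive or compact subgroup.
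\end{proof}

In particular, the conjecture holds for every subvariety which is preserved by infinitely many unitary transformations, provided that they induce infinitely many automorphisms of it.

\begin{rmk}
The bound on the dimension is sharp. The varieties $\mathrm{Gr}(2,5)\subset\PP^9$ and $S_{10}\subset\PP^{15}$ are homogeneous and satisfy $3n=2N$. They have $(n,c,k)=(6,3,2)$ and $(10,5,3)$ respectively, so both attain equality in Proposition \ref{conic}. All their lines are regular. What fails for them is \eqref{barthL} in degree $j=z$, and with it Lemma \ref{nonempty}.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BC} E. Ballico and L. Chiantini, \emph{On smooth subcanonical varieties of codimension $2$ in $\PP^n$, $n\geq4$}, Ann. Mat. Pura Appl. 135 (1983), 99--117.

\bibitem{Ba} W. Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. 92 (1970), 951--967.

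\bibitem{BEL} A. Bertram, L. Ein and R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991), 587--602.

\bibitem{Ein} L. Ein, \emph{Varieties with small dual varieties, I}, Invent. Math. 86 (1986), 63--74.

\bibitem{Fa} G. Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. 62 (1981), 393--401.

\bibitem{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Ha} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974), 1017--1032.

\bibitem{Hw} J.-M. Hwang, \emph{Geometry of minimal rational curves on Fano manifolds}, ICTP Lect. Notes 6 (2001), 335--393.

\bibitem{IS} N. Ilten and H. S\"u\ss, \emph{Equivariant vector bundles on $T$-varieties}, Transform. Groups 20 (2015), 1043--1073.

\bibitem{IR} P. Ionescu and F. Russo, \emph{Manifolds covered by lines and the Hartshorne Conjecture for quadratic manifolds}, Amer. J. Math. 135 (2013), 349--360; arXiv:1209.2047.

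\bibitem{IR2} P. Ionescu and F. Russo, \emph{Remarks on defective Fano manifolds}, arXiv:1702.00625.

\bibitem{Ka} T. Kaneyama, \emph{Torus-equivariant vector bundles on projective spaces}, Nagoya Math. J. 111 (1988), 25--40.

\bibitem{Kl} A. A. Klyachko, \emph{Equivariant bundles on toral varieties}, Math. USSR-Izv. 35 (1990), 337--375.

\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Ku} S. Kumar, \emph{Equivariant analogue of Grothendieck's theorem for vector bundles on $\PP^1$}, in: A tribute to C. S. Seshadri, Birkh\"auser, 2003, 500--501.

\bibitem{La} M. E. Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. 19 (1973), 251--260.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{Mu} S. Mukai, \emph{Biregular classification of Fano $3$-folds and Fano manifolds of coindex $3$}, Proc. Nat. Acad. Sci. U.S.A. 86 (1989), 3000--3002.

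\bibitem{Ran} Z. Ran, \emph{On projective varieties of codimension $2$}, Invent. Math. 73 (1983), 333--336.

\bibitem{Sa} E. Sato, \emph{Varieties which have two projective space bundle structures}, J. Math. Kyoto Univ. 25 (1985), 445--457.

\bibitem{Ta} H. Tango, \emph{On $(n-1)$-dimensional projective spaces contained in the Grassmann variety $\mathrm{Gr}(n,1)$}, J. Math. Kyoto Univ. 14 (1974), 415--460.

\bibitem{Zak} F. L. Zak, \emph{Tangents and secants of algebraic varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

\bibitem{deg} \emph{On projective varieties of degree less than their dimension}, preprint, arXiv:2612.15357.

\end{thebibliography}

\end{document}
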